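\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem*{cor}{Corollary}
\newtheorem*{cproof}{Corollary to the Proof}

\newcommand{\fftp}{falsification by fellow traveler property}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Finf}{F$_\infty$}

\begin{document}

\title[Higher finiteness and cone types]{Higher finiteness, cone types and the falsification by fellow traveler property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group with a regular language of geodesics, and so any group with the \fftp, is almost convex and of type \Finf, with at most exponential isoperimetric functions of all orders. Under the \fftp\ the second order isoperimetric function is at most polynomial.
\end{abstract}

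\maketitle

\section{Introduction}

Neumann and Shapiro \cite{NS} introduced the \fftp\ and showed that it makes the language of all geodesics regular. The converse fails \cite{Elder05}. Groups known to have the property for a suitable generating set include hyperbolic, virtually abelian, Coxeter, Garside and Dyer groups; see \cite{Howarth} and the references there.

A group has type F$_n$ if it admits an Eilenberg--MacLane space whose $n$-skeleton is finite, and type \Finf\ if this holds for every $n$. Adapting an argument of Gersten \cite{Gersten}, Elder \cite{Elder02} proved that the \fftp\ implies type F$_3$ and an exponential bound on the second order isoperimetric function. He left the higher dimensions open, and F$_3$ is still the finiteness property recorded in \cite{Howarth}. Under the related hypothesis of stable intervals, Lang \cite{Lang} obtained a proper action on a locally finite contractible complex, but this action need not be cocompact.

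Here we settle all dimensions, under a strictly weaker hypothesis than Elder's. Theorem \ref{main} says that a group with finitely many cone types, or equivalently a regular language of geodesics, is almost convex and of type \Finf. As far as we know, even finite presentability is new in this generality. For example, the kernel of the map from a product of $n$ free groups of rank two to $\Z$ sending each basis element to $1$ is not of type F$_n$ \cite{BB}. So for no $n$ does it have a generating set with regular geodesics. The method also shows that groups acting geometrically on graphs with stable intervals, such as weakly modular graphs, are of type \Finf. In Theorem \ref{poly} we improve Elder's exponential bound to a polynomial one.

As in \cite{Gersten,Elder02}, we push cycles towards a basepoint. The difficulty is to fill a small cycle near the boundary of a large ball, without leaving the ball and without going far. We do this by letting the center of the ball slide towards the cycle as we look farther away from the cycle. Finiteness of cone types forces the center to arrive while we are still looking at a bounded region.

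We do not decide whether almost convexity alone implies type F$_3$, or whether the isoperimetric functions of order three and higher are polynomial.

\section{Cone types and almost convexity}

Let $\Gamma$ be a connected graph with path metric $d$. We work only with its vertices, and $B(x,n)$ is the set of vertices at distance at most $n$ from $x$. Radii are integers. Generating sets of groups are finite and closed under inversion.

A Cayley graph has the {\em \fftp} with constant $k\in\mathbb N$ if for each non-geodesic path $w$ there is a shorter path $u$ with the same endpoints such that $d(w(t),u(t))\le k$ for all $t$. Here paths have unit speed and then rest at their endpoints. The asynchronous version is equivalent \cite{Elder02}.

Following \cite{Lang}, put
$$\Cone(p,v)=\{y : d(p,y)=d(p,v)+d(v,y)\}.$$

\begin{defn}
$\Gamma$ has {\em cone height at most $N$} if for every vertex $v$, each strictly increasing chain of sets of the form $\Cone(p,v)$ has at most $N$ members.
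\end{defn}

In the Cayley graph of $(G,X)$ we have $\Cone(p,v)=v\,T(p^{-1}v)$, where $T(g)=\{h: |gh|=|g|+|h|\}$ is Cannon's {\em cone type} of $g$ \cite{Cannon84}. So finitely many cone types implies finite cone height. If $w$ is a geodesic word for $g$, then the words $u$ for which $wu$ is geodesic are exactly the geodesic words for elements of $T(g)$. By the Myhill--Nerode theorem, there are finitely many cone types if and only if the language of geodesics is regular. This holds under the \fftp\ by \cite[Proposition 4.1]{NS}.

The next two lemmas contain our only use of cone height. Let $\alpha$ be a geodesic from $z=\alpha(0)$ to $x=\alpha(L)$. For integers $0\le t\le L$ put
$$f_t(y)=t+d(\alpha(t),y).$$
Then $f_0=d(z,\cdot)$, $f_L=L+d(x,\cdot)$, and $0\le f_t-f_{t-1}\le 2$. Say that $y$ {\em jumps at time $t$} if $f_t(y)>f_{t-1}(y)$. Since $f_L(y)-f_0(y)\le 2d(x,y)$, the vertex $y$ jumps at most $2d(x,y)$ times.

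\begin{lem}\label{last}
Suppose $\Gamma$ has cone height at most $N$, and fix $T\le L$. For each vertex that jumps at some time up to $T$, record the last such time. Then fewer than $N$ different times are recorded.
\end{lem}

\begin{proof}
For $t\le T$ put $U_t=\Cone(\alpha(t),\alpha(T))$. Then $y\in U_t$ if and only if $f_t(y)=f_T(y)$. Hence $U_0\subseteq U_1\subseteq\dots\subseteq U_T$, and $y$ records the time $t$ exactly when $y\in U_t\setminus U_{t-1}$. At most $N-1$ of these inclusions are strict.
\end{proof}

\begin{lem}\label{stop}
Suppose $\Gamma$ has finite cone height, and let $\rho_1,\rho_2,\dots$ be any sequence of natural numbers. There is a constant $M$, independent of $\alpha$, with the following property. If $0<t_1<\dots<t_s\le L$, and for each $i$ some vertex $y_i\in B(x,\rho_i)$ jumps at time $t_i$, then $s\le M$.
\end{lem}

\begin{proof}
Let $N$ bound the cone height, put $t_0=0$, and let $S_i$ be the set of $q\in\{1,\dots,s\}$ such that $y_i$ jumps at some time in $(t_{q-1},t_q]$. Then
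\begin{enumerate}
\item[(i)] $i\in S_i$ and $|S_i|\le 2\rho_i$;
\item[(ii)] for each $Q\le s$, the numbers $\max(S_i\cap[1,Q])$ with $i\le Q$ take fewer than $N$ values.
\end{enumerate}
The second statement follows from Lemma \ref{last} with $T=t_Q$.

Suppose there are examples with $s$ arbitrarily large. For each $Q$ there are only finitely many possible lists $(S_i\cap[1,Q])_{i\le Q}$. A diagonal argument therefore gives an infinite sequence $S_1,S_2,\dots$ of sets of positive integers satisfying (i) for all $i$ and (ii) for all $Q$. Each $S_i$ is finite and $\max S_i\ge i$, so some $N$ of these sets have distinct maxima. Taking $Q$ to be the largest of these maxima contradicts (ii).
\end{proof}

We now formulate almost convexity in higher dimensions. A {\em $j$-simplex} is an ordered $(j+1)$-tuple of vertices, with repetitions allowed. Let $C_j$ be the free abelian group on the $j$-simplices, with the usual boundary $\partial$. A $0$-cycle is a $0$-chain whose coefficients sum to zero. A chain {\em lies in} a set if all of its vertices do. Its {\em mesh} is the largest diameter of one of its simplices, and its {\em norm} $\|c\|$ is the sum of the absolute values of its coefficients.

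The {\em join} $v*c$ is obtained by putting the vertex $v$ in front of each simplex of $c$. If $c$ is a cycle then $\partial(v*c)=c$. So a cycle lying in a set of diameter at most $R$ bounds, in that set, a chain of the same norm and of mesh at most $R$.

\begin{defn}
$\Gamma$ is {\em almost convex in dimension $j$} if there are functions $R_j(r)$ and $E_j(r,D)$ such that the following holds for all $z,x,n,r,D$. Every $j$-cycle $c$ of mesh at most $r$ lying in $B(z,n)\cap B(x,D)$ bounds a chain that lies in $B(z,n)\cap B(x,E_j(r,D))$, has mesh at most $R_j(r)$, and has norm at most $E_j(r,D)\|c\|$.
\end{defn}

It is essential that $R_j$ does not depend on $D$. We always take these functions to be integer valued and non-decreasing, with $R_j(r)\ge r$ and $E_j(r,D)\ge D$.

Recall that $\Gamma$ is {\em almost convex} if any two vertices of a ball that are at most $2$ apart are joined inside the ball by a path of uniformly bounded length. Cannon \cite{Cannon87} proved that a group with an almost convex Cayley graph is finitely presented, with at most exponential isoperimetric function.

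\begin{propn}\label{ac}
If $\Gamma$ is almost convex in dimension $0$, it is almost convex.
\end{propn}

\begin{proof}
Let $R=R_0(0)$, and let $g,g'\in B(z,n)$ with $d(g,g')\le2$. If $n\le R$, join them through $z$. Otherwise move each at most $R$ steps towards $z$, reaching $h,h'\in B(z,n-R)$. The cycle $h'-h$ bounds a $1$-chain in $B(z,n-R)$ of mesh at most $R$ and norm at most $2E_0(0,2R+2)$. Some of its simplices form a sequence connecting $h$ to $h'$. Replacing these by geodesics gives a path of bounded length in $B(z,n)$.
\end{proof}

\section{The main theorem}

We will push cycles down functions that look locally like distance functions, although the center may vary from place to place.

\begin{defn}
Let $\ell\ge 8$. An integer valued function $F$ on the vertices, bounded below, is an {\em $\ell$-funnel} if each vertex $v$ can be assigned a vertex $p_v$ and an integer $a_v$ so that
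\begin{enumerate}
\item[(F1)] $F(v)=a_v+d(p_v,v)$, and $|F(y)-a_v-d(p_v,y)|\le2$ for all $y\in B(v,\ell)$;
\item[(F2)] the set $Z=\{v: d(v,p_v)\le2\}$ has diameter at most $8$.
\end{enumerate}
\end{defn}

For example, $d(z,\cdot)$ is an $\ell$-funnel for every $\ell\ge8$.

Let $F$ be an $\ell$-funnel with minimum $m$. If $v\notin Z$, then moving three steps from $v$ towards $p_v$ lowers $F$ by at least $1$, by (F1). So the minimum is attained in $Z$. Applying (F1) at a minimizing vertex shows that $F\le m+10$ on $Z$. Repeating the three-step move until we reach $Z$, we obtain the following for all integers $\epsilon,s\ge0$:
\begin{enumerate}
\item[(a)] each $v$ is within $3\epsilon$ of a vertex $v'$ with $F(v')\le\max\{F(v)-\epsilon,\,m+10\}$;
\item[(b)] the set $\{F\le m+s\}$ has diameter at most $6s+8$.
\end{enumerate}

The next lemma is a chain-level form, for funnels, of the drum construction of \cite{Gersten,Elder02}. Height-decreasing chain maps of this kind are also familiar from \cite{BR}.

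\begin{lem}\label{push}
Let $j\ge0$, and suppose $\Gamma$ is almost convex in all dimensions less than $j$. For each $r$ there are constants $\ell,R,K$, depending only on $j$, $r$ and the functions $R_i,E_i$ with $i<j$, such that the following holds. If $F$ is an $\ell$-funnel with minimum $m$, then every $j$-cycle $c$ of mesh at most $r$ in $\{F\le n\}$ bounds a chain in $\{F\le n\}$ of mesh at most $R$ and norm at most $K^{n-m}\|c\|$.
\end{lem}

\begin{proof}
Put $\mu_0=0$ and $\mu_i=R_{i-1}(\mu_{i-1})$ for $1\le i\le j$. We may enlarge $r$ so that $r\ge\mu_j$. Put
$$\epsilon=4j+1,\quad D_0=3\epsilon,\quad D_i=E_{i-1}(\mu_{i-1},D_{i-1}+r),\quad \ell=\max\{8,D_j\}.$$
Given $F$, let $n_0=m+10+\epsilon$. For a simplex $\sigma$, let $h(\sigma)$ be the larger of $n_0$ and the maximum of $F$ on $\sigma$.

We construct a chain map $\phi$ on the simplices of diameter at most $r$ and dimension at most $j$. For an $i$-simplex $\sigma$ with first vertex $v$ we require that
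\begin{equation}\label{carrier}
\begin{gathered}
\phi(\sigma)\text{ has mesh at most }\mu_i,\text{ and}\\
\phi(\sigma)\text{ lies in } B(v,D_i)\cap\{F\le h(\sigma)-\epsilon+4i\}.
\end{gathered}
\end{equation}
On vertices put $\phi(v)=v'$ as in (a). Now let $i\ge1$ and $H=h(\sigma)-\epsilon+4(i-1)$. By induction $\phi(\partial\sigma)$ is a cycle of mesh at most $\mu_{i-1}$ lying in $B(v,D_{i-1}+r)\cap\{F\le H\}$. Since $D_{i-1}+r\le D_i\le\ell$, (F1) shows that it lies in the ball $B(p_v,H+2-a_v)$. Almost convexity in dimension $i-1$ fills it by a chain $\phi(\sigma)$ of mesh at most $\mu_i$ in
$$B(p_v,H+2-a_v)\cap B(v,D_i).$$
By (F1) again, $F\le H+4$ on this set. This gives \eqref{carrier}. Each step multiplies norms by at most $(i+1)D_i$, so $\|\phi(\sigma)\|\le K_1$ for a constant $K_1\ge1$.

Define $\psi(v)=v*(v-\phi v)$ on vertices, and inductively
$$\psi(\sigma)=v*(\sigma-\phi\sigma-\psi\partial\sigma).$$
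The bracket is a cycle, so $\partial\psi+\psi\partial=1-\phi$. Every vertex of $\psi(\sigma)$ belongs to $\sigma$ or to $\phi(\tau)$ for some face $\tau$ of $\sigma$, possibly $\sigma$ itself. Hence $\psi(\sigma)$ lies in $B(v,r+\ell)\cap\{F\le h(\sigma)\}$. Its norm is at most a constant $K_2$.

Suppose $c$ lies in $\{F\le n\}$ with $n>n_0$. Then $c-\phi c=\partial\psi c$, and $\psi c$ lies in $\{F\le n\}$. By \eqref{carrier} and the choice of $\epsilon$, the cycle $\phi c$ lies in $\{F\le n-1\}$. Its mesh is at most $\mu_j\le r$, so we may repeat.

For general $n$, put $q=\max\{0,n-n_0\}$. Then $\phi^qc$ lies in $\{F\le\min\{n,n_0\}\}$. Choosing a vertex $o$ with $F(o)=m$, we see that $c$ bounds
$$\psi(c+\phi c+\dots+\phi^{q-1}c)+o*\phi^qc .$$
This chain lies in $\{F\le n\}$. By (b) its mesh is at most $R=\max\{2(r+\ell),\,6(10+\epsilon)+8\}$. Its norm is at most $(K_1+K_2)^q\|c\|$, and $q\le n-m$ unless $c=0$.
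\end{proof}

\begin{thm}\label{main}
Suppose $(G,X)$ has finitely many cone types. This holds in particular if $(G,X)$ has the \fftp. Then the Cayley graph is almost convex in every dimension, and $G$ is of type \Finf.
\end{thm}

\begin{proof}
Almost convexity in the dimensions below $j$ lets us fill $j$-cycles in the sublevel sets of a funnel. To obtain almost convexity in dimension $j$, we need a funnel with a bounded sublevel set that lies between $B(z,n)\cap B(x,D)$ and $B(z,n)$. We build this first. In the first two steps, $\Gamma$ may be any connected graph of finite cone height.

\medskip
\noindent\textbf{Constructing the funnel}

\noindent
We claim that for all $D\ge0$ and $\ell\ge8$ there is $E\ge D$ with the following property. For all vertices $z,x$, with $L=d(z,x)$, there is an $\ell$-funnel $F$ such that
\begin{equation}\label{funnel}
\begin{aligned}
F&\ge d(z,\cdot) &&\text{everywhere},\\
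F&=d(z,\cdot) &&\text{on } B(x,D),\\
F&=L+d(x,\cdot) &&\text{outside } B(x,E).
\end{aligned}
\end{equation}

Put $\rho_i=D+i\ell$ for $i\ge0$. Let $M$ be given by Lemma \ref{stop}, and put $E=\rho_M$. Choose a geodesic $\alpha$ from $z$ to $x$, and let $t_0=0$. As long as $t_{i-1}<L$, let $t_i$ be the first time after $t_{i-1}$ at which some vertex of $B(x,\rho_i)$ jumps. There is such a time, because $\alpha(L-1)$ jumps at time $L$. The process ends with $t_s=L$, and $s\le M$ by Lemma \ref{stop}. No vertex of $B(x,\rho_i)$ jumps strictly between $t_{i-1}$ and $t_i$, so
\begin{equation}\label{close}
0\le f_{t_i}-f_{t_{i-1}}\le 2\quad\text{on } B(x,\rho_i).
\end{equation}

Let $i(v)$ be the least $i\ge0$ with $v\in B(x,\rho_i)$, or $s$ if that is smaller. Define
$$a_v=t_{i(v)},\qquad p_v=\alpha(a_v),\qquad F(v)=f_{a_v}(v)=a_v+d(p_v,v).$$
Then \eqref{funnel} is immediate.

To check (F1), suppose $d(v,y)\le\ell$. Then $i(v)$ and $i(y)$ differ by at most $1$. If they are equal, $F(y)=f_{a_v}(y)$. Otherwise they are $i-1$ and $i$ in some order, with $i\le s$. The vertex with index $i-1$ lies in $B(x,\rho_{i-1})$, so both vertices lie in $B(x,\rho_i)$. Now \eqref{close} gives $|F(y)-f_{a_v}(y)|\le2$.

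To check (F2), take $v,w\in Z$ with $d(x,v)\le d(x,w)$, so that $a_v\le a_w$. Then
$$L-a_v=d(x,p_v)\le d(x,v)+2\le d(x,w)+2\le L-a_w+4 .$$
Hence $d(p_v,p_w)=a_w-a_v\le4$ and $d(v,w)\le8$. This proves the claim.

\medskip
\noindent\textbf{Filling inside balls}

\noindent
Let $j\ge0$, and assume that $\Gamma$ is almost convex in all dimensions less than $j$. Given $r$, take $\ell,R,K$ from Lemma \ref{push}. Given $D$, take $E$ from the claim.

Let $c$ be a $j$-cycle of mesh at most $r$ in $B(z,n)\cap B(x,D)$. Since $B(x,D)\subseteq B(z,L+D)$, we may assume that $n\le L+D$. With $F$ as in \eqref{funnel},
$$B(z,n)\cap B(x,D)\ \subseteq\ \{F\le n\}\ \subseteq\ B(z,n)\cap B(x,E).$$
Also $\min F\ge L-E$. By Lemma \ref{push}, $c$ bounds a chain in $B(z,n)\cap B(x,E)$ of mesh at most $R$ and norm at most $K^{D+E}\|c\|$. As $R$ does not depend on $D$, the graph is almost convex in dimension $j$. By induction this holds for every $j$.

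Applying Lemma \ref{push} to $F=d(z,\cdot)$, we find that for all $j$ and $r$ there are $R$ and $K$ such that
\begin{equation}\label{balls}
\parbox{0.82\textwidth}{every $j$-cycle $c$ of mesh at most $r$ in a ball of radius $n$ bounds, in that ball, a chain of mesh at most $R$ and norm at most $K^n\|c\|$.}
\end{equation}

\medskip
\noindent\textbf{Attaching cells}

\noindent
Now let $\Gamma$ be the Cayley graph. By Proposition \ref{ac} and Cannon's theorem, $G$ is finitely presented. Let $Y_2$ be the Cayley complex of a finite presentation. Suppose that $j\ge2$ and that we have a $(j-1)$-connected, $j$-dimensional free $G$-complex $Y_j$ with finitely many orbits of cells. Let $A_*$ be its cellular chain complex.

The complex $C_*$ is a free resolution of $\Z$ over $\Z G$, and the augmented complex $A_*$ is free and exact below degree $j$. So there are equivariant, augmentation preserving chain maps $u:A_*\to C_*$ and $w:C_*\to A_*$ in degrees at most $j$. There is also an equivariant homotopy $\eta$ with $1-wu=\partial\eta+\eta\partial$ in degrees less than $j$. All chains in $u(A_j)$ have mesh at most some $r$. Take $R$ from \eqref{balls}, and consider the following $j$-cycles of $Y_j$:
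\begin{itemize}
\item $e-wu(e)-\eta\partial e$, for each $j$-cell $e$;
\item $w(\partial\tau)$, for each $(j+1)$-simplex $\tau$ of diameter at most $R$.
\end{itemize}
They fall into finitely many $G$-orbits. If $a$ is any $j$-cycle of $Y_j$, then $u(a)=\partial b$ for some $b$ of mesh at most $R$, and
\begin{equation}\label{sum}
a=(a-wu(a)-\eta\partial a)+w(\partial b).
\end{equation}
So $a$ is a sum of at most $\|a\|+\|b\|$ of the listed cycles and their negatives.

By the Hurewicz theorem, $\pi_j(Y_j)$ is the group of $j$-cycles. Attaching one free orbit of $(j+1)$-cells for each orbit in the list therefore gives a $j$-connected complex $Y_{j+1}$. The union of all the $Y_j$ is contractible, and its quotient by $G$ is an Eilenberg--MacLane space with finite skeleta.
\end{proof}

For $j\ge2$, the {\em $j$th order isoperimetric function} bounds the number of $(j+1)$-cells needed to fill a $j$-sphere made of at most $V$ cells of dimension $j$. That is, it bounds the number of attaching maps needed to express the class of the sphere in $\pi_j(Y_j)$. Up to the usual equivalence it does not depend on the complex chosen \cite{AWP}.

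\begin{cproof}
If $(G,X)$ has finitely many cone types, then the isoperimetric functions of $G$ of all orders are at most exponential.
\end{cproof}

\begin{proof}
The first order case follows from almost convexity. For $j\ge2$, the sphere gives a cellular cycle $a$ with $\|a\|\le V$, and $\|u(a)\|\le CV$ for a constant $C$. Split $u(a)$ into connected pieces, where two simplices are adjacent if they share a vertex. Each piece is a cycle and lies in a ball of radius $rCV$. By \eqref{balls} we may choose $b$ with $\|b\|\le K^{rCV}CV$. Now apply \eqref{sum} and the Hurewicz theorem.
\end{proof}

\begin{cor}
Suppose $G$ acts properly and cocompactly on a connected, locally finite graph $\Gamma$ that has only finitely many sets $\Cone(p,v)$ for each $v$. Then $G$ is of type \Finf.
\end{cor}

\begin{proof}
By cocompactness $\Gamma$ has finite cone height, so it is almost convex and satisfies \eqref{balls}. Cannon's argument \cite{Cannon87}, which uses only the metric, fills every loop of $\Gamma$ by loops of bounded length. Hence $G$ is finitely presented.

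The complex of all simplices is acyclic, and its cell stabilizers are finite. Filter it by mesh. Each term has finitely many orbits of cells in each dimension, and by \eqref{balls} its reduced homology in any given degree dies in some later term. By Brown's criterion \cite[Theorem 2.2]{Brown}, $G$ is of type FP$_\infty$. A finitely presented group of type FP$_\infty$ is of type \Finf\ \cite{Wall}.
\end{proof}

Lang \cite{Lang} showed that a locally finite graph with stable intervals has finitely many cones at each vertex, and weakly modular graphs have stable intervals \cite[Lemma 6.5]{CCGHO}. So the corollary applies to both classes.

\section{The second order isoperimetric function}

The constant $M$ of Lemma \ref{stop} comes from a compactness argument. In dimensions $0$ and $1$ the \fftp\ lets us avoid it, and get estimates that hold at all scales at once.

Say that a connected graph has {\em property $L(\kappa)$}, for an integer $\kappa\ge1$, if the following holds. Whenever $s,t,e\ge0$ and $s+t\ge d(p,q)$, each vertex of $B(p,s+e)\cap B(q,t)$ is within $\kappa e$ of $B(p,s)\cap B(q,t)$. Let $\Gamma_\mu$ be the graph obtained from $\Gamma$ by joining all pairs of vertices at distance at most $\mu$.

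\begin{lem}\label{lens}
If $\Gamma$ has the \fftp\ with constant $k$, then $\Gamma_\mu$ has property $L(k+1)$ for every integer $\mu\ge1$.
\end{lem}

\begin{proof}
Balls of radius $s$ in $\Gamma_\mu$ are balls of radius $\mu s$ in $\Gamma$, so it is enough to treat $\Gamma$. By induction we may take $e=1$, and consider a vertex $v\in B(q,t)$ with $d(p,v)=s+1$. If $d(v,q)<t$, move $v$ one step towards $p$. Otherwise there is a path from $p$ through $v$ to $q$ of length $s+t+1$, which is not geodesic. It is $k$-fellow traveled by a path $u$ of length at most $s+t$. Then $u(s)$ lies in $B(p,s)\cap B(q,t)$ and is within $k+1$ of $v$.
\end{proof}

The case of dimension $1$ in the next lemma is a version of Elder's construction of the base of a drum \cite{Elder02}.

\begin{lem}\label{low}
A graph with property $L(\kappa)$ is almost convex in dimensions $0$ and $1$, with functions depending only on $\kappa$.
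\end{lem}

\begin{proof}
We first show that if $y,y'\in B(p,s)\cap B(q,t)$, then $y'-y$ bounds a $1$-chain in this set of mesh at most $2\kappa$ and norm at most $s$. Let $p=p_0,\dots,p_s=y$ run along a geodesic and then rest at $y$. The sets $\Lambda_i=B(p_i,s-i)\cap B(q,t)$ contain $y$ and lie in $\Lambda_0$, and $\Lambda_s=\{y\}$. Since $\Lambda_i\subseteq B(p_{i+1},s-i+1)\cap B(q,t)$, each vertex of $\Lambda_i$ is within $2\kappa$ of $\Lambda_{i+1}$. Starting at $y'$ and taking $s$ such steps gives the chain. Applied to $B(x,D)\cap B(z,n)$, this settles dimension $0$.

Now let $c\ne0$ be a $1$-cycle of mesh at most $r$ in $B(z,n)\cap B(x,D)$. We may assume that $r\ge2\kappa$ and, after doubling $D$, that $x$ is a vertex of $c$. Put $H=\min\{n,\kappa D\}$ and choose $p\in B(x,H)\cap B(z,n-H)$. For each vertex $v$ of $c$, property $L(\kappa)$ gives a vertex
$$q_v\in B(v,H)\cap B(z,n-H)\quad\text{with}\quad d(p,q_v)\le\kappa D.$$
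In fact $d(p,q_v)\le H$, since $p=q_v=z$ when $H=n$. So the ball $B_v=B(q_v,H+r)$ contains $p$ and $B(v,r)$, and it lies in $B(z,n+r)\cap B(x,3H+r)$.

By the first paragraph, $v-p$ bounds a chain $\gamma_v$ in $B_v$. For each simplex $\sigma=(v,w)$ of $c$, it also bounds a chain $\gamma_\sigma$ in $B_v\cap B_w$. These chains have mesh at most $r$ and norm at most $H+r$. In the identity
$$\sigma+\gamma_v-\gamma_w=(\gamma_v-\gamma_\sigma)+(\gamma_\sigma+\sigma-\gamma_w),$$
the two brackets are cycles in $B_v$ and $B_w$ respectively. Summing over $c$, the left side gives $c$, because $\partial c=0$.

Fill each bracket in its ball, using Lemma \ref{push} with $j=1$ and the distance from the center. We get a filling of $c$ in $B(z,n+r)\cap B(x,3H+r)$. Its mesh is bounded in terms of $\kappa$ and $r$, and its norm is at most $\|c\|$ times a function of $\kappa$, $r$ and $D$. Finally, move each vertex outside $B(z,n)$ at most $r$ steps into $B(z,n)$. This induces a chain map that fixes $c$, does not increase norms, and increases mesh by at most $2r$.
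\end{proof}

We finish by repeatedly halving the mesh, a standard route to polynomial bounds \cite{Papasoglu,Riley}.

\begin{thm}\label{poly}
If $(G,X)$ has the \fftp\ with constant $k$, then the second order isoperimetric function of $G$ is bounded by a polynomial whose degree depends only on $k$.
\end{thm}

\begin{proof}
By Lemmas \ref{lens} and \ref{low}, Lemma \ref{push} applies to every $\Gamma_\mu$ for $j\le2$, with constants depending only on $k$. So there are integers $1=r_0\le r_1\le r_2\le r_3$ and $K$, depending only on $k$, for which the following holds in $\Gamma$ for all $\mu\ge1$ and $j\le2$. Every $j$-cycle $c$ of mesh at most $r_j\mu$ in a ball of radius $n\mu$ bounds, in that ball, a chain of mesh at most $r_{j+1}\mu$ and norm at most $K^n\|c\|$.

Put $\lambda=2r_3$. We define a chain map $\theta_\mu$ on the simplices of dimension at most $3$ and diameter at most $\lambda\mu$. It fixes the simplices of diameter at most $\mu$. For any other $j$-simplex $\sigma$, with first vertex $v$, let $\theta_\mu(\sigma)$ be a filling as above of $\theta_\mu(\partial\sigma)$ in $B(v,j\lambda\mu)$. By induction on $j$ this is well defined, and $\theta_\mu(\sigma)$ has mesh at most $r_j\mu\le\lambda\mu/2$. Its norm is at most a constant $P$ depending only on $k$.

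Let $c$ be a $2$-cycle of mesh at most $r$ in a ball of radius $n$, where $r,n\ge1$, and put $q=\lceil\log_2n\rceil$. The join of $c$ with the center is a filling of norm $\|c\|$ and mesh at most $2n\le\lambda2^qr$. Apply $\theta_\mu$ to it for $\mu=2^qr,2^{q-1}r,\dots,r$ in turn. Each of these maps fixes $c$. The result is a filling of $c$ of mesh at most $\lambda r/2$ and norm at most
$$P^{q+1}\|c\|\le P^2n^{\log_2P}\|c\|.$$
Use this estimate in place of \eqref{balls} when attaching $3$-cells in the proof of Theorem \ref{main}, and in the Corollary to the Proof. A sphere of area $V$ is then filled by $O(V^{1+\log_2P})$ cells.
\end{proof}

\end{document}
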